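\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\diam}{diam}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}

\title{Removing concentration of mass from families of cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

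\begin{abstract}
We show that the no concentration of mass hypothesis can be removed from the definition of min-max widths, in every codimension and for any number of parameters. Every flat continuous family of cycles of positive dimension can be deformed to a mass continuous family while the mass of each member almost does not increase.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a compact Riemannian $n$-manifold, possibly with boundary, and let $1\leq k\leq n-1$. We fix a coefficient group $G=\Z$ or $G=\Z_{\nu}$ and write $\cZ_{k}=\cZ_{k}(M,\partial M;G)$ for the group of relative $k$-cycles of finite mass. Min-max theory uses two topologies on this group. The flat norm $\cF$ gives the one whose homotopy groups were computed by Almgren \cite{Alm}, and Guth's treatment \cite{Guth} of Gromov's volume spectrum \cite{Gro} is based on flat continuous families. The mass $\mass$ gives a much finer one, and the regularity theory of Pitts \cite{Pitts} requires families whose neighboring members are close in mass. To connect the two theories, one has to turn a family of the first kind into one of the second kind without making its members heavier.

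The difficulty is that mass can accumulate at a point. For example, let $T_{j}$ be a union of $j$ concentric circles in the plane with radii between $1/j$ and $2/j$. Then $\cF(T_{j})\to0$, although $T_{j}$ has mass at least $2\pi$ inside a ball of radius $2/j$. The usual interpolation between two nearby cycles modifies them in one small ball at a time, and its cost is comparable to their mass in that ball. For families containing cycles like $T_{j}$, this cost is not small at any scale.

For this reason Marques and Neves \cite{MN14,MN17} work with families $F:X\to\cZ_{k}$ having \emph{no concentration of mass}, that is,
\begin{equation}\label{Eq ncm}
\lim_{r\to0}\ \sup_{x\in X}\ \sup_{y\in M}\|F(x)\|(B(y,r))=0.
\end{equation}
Condition \eqref{Eq ncm} is part of the definition of the widths in the Weyl laws of Liokumovich, Marques and Neves \cite{LMN}, of Guth and Liokumovich \cite{GL} and of Staffa \cite{StaW}. There are two situations in which concentration has been dealt with. Pitts \cite[Lemmas 3.7 and 3.8]{Pitts} joined two nearby cycles by a discrete path with a sharp mass bound, which is what is needed for one parameter (see also \cite{Gua}). Zhou \cite[Section 5]{Zhou} treated several parameters in codimension one, for boundaries of Caccioppoli sets, where small fillings are unique. As far as we know, the question whether \eqref{Eq ncm} changes the widths has remained open for multiparameter families in higher codimension. We prove that it never does.

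\begin{theorem}\label{Thm main}
Let $X\subseteq\R^{d}$ be compact and let $Y\subseteq X$ be closed, possibly empty. Let $F:X\to\cZ_{k}$ be flat continuous, with $F|_{Y}$ mass continuous. For every $\varepsilon>0$ there is a flat continuous homotopy $F_{t}:X\to\cZ_{k}$, $t\in[0,1]$, with $F_{0}=F$ and such that
\begin{enumerate}
\item The map $(x,t)\mapsto F_{t}(x)$ is mass continuous on $X\times(0,1]$, and so is its restriction to $Y\times[0,1]$.
\item $\cF(F_{t}(x)-F(x))\leq\varepsilon$ for all $x$ and $t$.
\item $\mass(F_{t}(x))\leq(1+\varepsilon)\mass(F(x))+\varepsilon$ for all $x$ and $t$.
\end{enumerate}
\end{theorem}

Mass continuous families over compact spaces satisfy \eqref{Eq ncm}, so $F_{1}$ has no concentration of mass. Our second result needs no information about the masses of the $F(x)$. It is enough that these cycles be close to cycles of bounded mass, which need not be chosen continuously.

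\begin{theorem}\label{Thm nbhd}
Given $L\geq0$, $d\in\mathbb{N}$ and $\varepsilon>0$, there is a flat open set $\cO\subseteq\cZ_{k}$ containing $\{\mass\leq L\}$ with the following property. If $F(X)\subseteq\cO$ in Theorem \ref{Thm main}, then the homotopy can be chosen so that in addition $\mass(F_{1}(x))\leq L+\varepsilon$ for all $x\in X$.
\end{theorem}

Let $\alpha\neq0$ be a singular cohomology class of $(\cZ_{k},\cF)$ with coefficients in a field. Its width is
\begin{equation*}
W_{\cF}(\alpha)=\inf\Big\{\sup_{x\in X}\mass(F(x)):F^{*}\alpha\neq0\Big\},
\end{equation*}
where $F$ ranges over flat continuous maps from finite complexes. We define $W_{\mathrm{nc}}(\alpha)$ in the same way using only maps which satisfy \eqref{Eq ncm}, and $W_{\mass}(\alpha)$ using only mass continuous maps. Lusternik--Schnirelmann arguments naturally bound from below a fourth quantity (compare with $\mathbb{V}^{+}$ in \cite[Section 2]{Guth}):
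\begin{equation*}
W^{+}(\alpha)=\inf\{L:\alpha|_{\cO}\neq0\text{ for every flat open }\cO\supseteq\{\mass\leq L\}\}.
\end{equation*}

\begin{corollary}\label{Cor widths}
$W^{+}(\alpha)=W_{\cF}(\alpha)=W_{\mathrm{nc}}(\alpha)=W_{\mass}(\alpha)$.
\end{corollary}

Taking for $\alpha$ the powers of the fundamental cohomology class, we see that the $p$-widths are the same with or without \eqref{Eq ncm}. In particular, the Weyl laws quoted above hold for the widths defined by all flat continuous sweepouts. There is a corresponding statement for homotopy classes. For $\tau\in\{\mass,\cF\}$, let $[X,\cZ_{k}]_{\tau}^{L}$ be the set of $\tau$-continuous maps along which the supremum of the mass is less than $L$, modulo homotopies with the same two properties.

\begin{corollary}\label{Cor homotopy}
For every finite complex $X$ and every $L>0$, the natural map $[X,\cZ_{k}]_{\mass}^{L}\to[X,\cZ_{k}]_{\cF}^{L}$ is a bijection. Moreover, the identity $(\cZ_{k},\mass)\to(\cZ_{k},\cF)$ is a weak homotopy equivalence.
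\end{corollary}

\begin{remark}
The last sentence is the continuous counterpart of \cite[Theorem 4.6]{Pitts}, which concerns discrete maps. The point of the corollary is that the comparison holds at every level $L$. The assumption $k\geq1$ is necessary, since the mass topology on $0$-cycles is discrete.
\end{remark}

We interpolate by contracting small pieces of cycles one at a time and composing the contractions which belong to different parameters. Formulas of this type were used by Guth and Liokumovich \cite{GL} and, with nested rescalings at several scales, by Staffa \cite{Sta}. We combine them with three ingredients. The first is a ranking of the cycles by the scale at which they stop being concentrated, which leads to a cancellation in the mass estimate. The second is a way of cutting cycles that is additive, so that the formulas on adjacent simplices agree even though fillings are not unique. The third is a mass continuous substitute for rescaling.

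Section \ref{Sec prelim} collects the facts about chains that we use. Section \ref{Sec sketch} explains the construction for two and three cycles. Section \ref{Sec general} carries it out in $\R^{N}$, and then transfers it to $M$ and proves the results above.

\section{Preliminaries}\label{Sec prelim}

\subsection{Chains and cycles}

We refer to \cite[Sections 4.1 and 4.2]{Fed} and \cite{Fle}. All chains have compact support and coefficients in $G$. We write $\cI_{j}(\R^{N})$ for the rectifiable $j$-chains with rectifiable boundary and $\cZ_{j}(\R^{N})$ for the cycles among them. The mass measure of $A$ is $\|A\|$, and $N_{r}E$ is the closed $r$-neighborhood of a set $E$.

For $Z\in\cZ_{k}(\R^{N})$ let
\begin{equation*}
\Fill(Z)=\inf\{\mass(Q):Q\in\cI_{k+1}(\R^{N}),\ \partial Q=Z\},
\end{equation*}
and let $\mathcal{B}(T,\delta)=\{Z\in\cZ_{k}(\R^{N}):\Fill(Z-T)<\delta\}$. By the isoperimetric inequality, the distance $\Fill(Z-T)$ is uniformly equivalent to the flat distance. For cycles in a closed submanifold of $\R^{N}$ it is also uniformly equivalent to the intrinsic flat distance: a small filling can be sliced inside a tubular neighborhood and projected to the submanifold.

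We will use the following standard facts.
\begin{itemize}
\item For $O$ open, $Z\mapsto\|Z\|(O)$ is lower semicontinuous in the flat topology.
\item If $A$ is a rectifiable $k$-chain with $k\geq1$, then $\|A\|$ has no atoms. Hence sets of small diameter have uniformly small measure.
\item If $A$ is rectifiable and two Lipschitz maps agree on a Borel set $E$, then they push $A\llcorner E$ forward to the same chain.
\end{itemize}

An element of $\cZ_{k}(M,\partial M;G)$ is a rectifiable $k$-chain $T$ in $M$ with $\spt\partial T\subseteq\partial M$ and $\|T\|(\partial M)=0$. Its flat norm is the infimum of $\mass(A)+\mass(B)$ over rectifiable chains $A$, $B$ in $M$ with $\spt(T-A-\partial B)\subseteq\partial M$.

\subsection{The deformation theorem}

We need the Federer--Fleming deformation theorem in its averaged form, before a position of the grid is selected. See \cite[4.2.6--4.2.9 and 4.2.26]{Fed} and \cite{White}.

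\begin{theorem}\label{Thm deformation}
There is a constant $c_{N}\geq1$ with the following property. Let $r>0$ and let $\mathcal{A}$ be a countable subcomplex of the chain complex $\cI_{*}(\R^{N})$. For almost every $a\in[0,r]^{N}$ there are homomorphisms $P_{a},H_{a}:\mathcal{A}\to\cI_{*}(\R^{N})$, of degrees $0$ and $1$, such that for every $A\in\mathcal{A}$
\begin{enumerate}
\item $A=P_{a}A+\partial H_{a}A+H_{a}\partial A$ and $\partial P_{a}A=P_{a}\partial A$.
\item $P_{a}A$ is a cellular chain of the cubical grid with vertices $a+r\Z^{N}$.
\item $\spt H_{a}A\subseteq N_{c_{N}r}\spt A$.
\item The averages over $a$ of $\mass(P_{a}A)$ and $\mass(H_{a}A)$ are at most $c_{N}\mass(A)$ and $c_{N}r\mass(A)$ respectively.
\end{enumerate}
\end{theorem}

By a \emph{grid of width $\rho$} we mean the partition of $\R^{N}$ into the cubes $b+\rho(z+[0,1)^{N})$, $z\in\Z^{N}$, for some $b\in[0,\rho]^{N}$. For a cube $c$ and $A\in\cI_{j}(\R^{N})$ denote
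\begin{equation*}
S_{c}(A)=\partial(A\llcorner c)-(\partial A)\llcorner c.
\end{equation*}
Applying the slicing inequality to one coordinate after another shows that $A\llcorner c\in\cI_{j}(\R^{N})$ for almost every $b$, and that
\begin{equation}\label{Eq slicing}
\frac{1}{\rho^{N}}\int_{[0,\rho]^{N}}\sum_{c}\mass(S_{c}(A))\,db\leq\frac{2N}{\rho}\mass(A).
\end{equation}

\section{Motivation and sketch of the proof for two and three cycles}\label{Sec sketch}

This section is not used in the proofs. A single cycle $T_{0}$ is never concentrated: there is a scale $\rho_{0}$ such that each cube of side $\rho_{0}$ carries very little of its mass. Let $T_{1}$ be a cycle whose distance to $T_{0}$ is tiny in comparison with $\rho_{0}$. It may well be concentrated at that scale. Cutting a filling along a grid of width $\rho_{0}$, we write $T_{1}-T_{0}$ as a sum of cycles $\Pi_{c}(T_{1}-T_{0})$, each of them close in mass to $(T_{1}-T_{0})\llcorner c$. Then
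\begin{equation}\label{Eq edge}
T_{0}+\sum_{c}(h_{c})_{\#}\Pi_{c}(T_{1}-T_{0})
\end{equation}
goes from $T_{1}$ to $T_{0}$ as the maps $h_{c}$ shrink the cubes to points, one after another. In the cube which is moving, $T_{0}$ is counted twice but $T_{1}$ is counted only once. In the cubes which have already collapsed, $T_{1}$ has been replaced by $T_{0}$, and this costs almost nothing by lower semicontinuity. So only one of the two cycles has to be spread out. Comparison with a fixed limit cycle is also the basis of the arguments in \cite{Pitts,Zhou}.

Now take three cycles with scales $\rho_{0}\geq\rho_{1}\geq\rho_{2}$. We would like to join $T_{1}$ to $T_{2}$ by \eqref{Eq edge} and then contract this whole path to $T_{0}$. A grid may be unsuitable for some cycles of the path, so we make all the cuts before moving anything. This gives
\begin{equation*}
T_{0}+\sum_{c_{0}}(h_{c_{0}})_{\#}\Pi_{c_{0}}(T_{1}-T_{0})+\sum_{c_{0},c_{1}}(h_{c_{0}}\circ h_{c_{1}})_{\#}\Pi_{c_{0}}\Pi_{c_{1}}(T_{2}-T_{1}).
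\end{equation*}
When all the $h_{c_{1}}$ are the identity, this should be the path from $T_{0}$ to $T_{2}$. That is true if $\Pi_{c_{0}}$ is additive. Arbitrary small fillings do not have this property in higher codimension, but those given by the operator $H_{a}$ of Theorem \ref{Thm deformation} do.

Finally, the $h_{c}$ cannot be homotheties, because a cycle is usually far in mass from its rescaled copies. We let the ratio depend on the point, in such a way that during a short time it changes only on a set of small measure.

\section{Interpolation with any number of parameters}\label{Sec general}

In Sections \ref{Sec cuts} to \ref{Sec estimates} we fix $\eta\in(0,1)$ and $m\in\mathbb{N}$, and we set $D=2^{m}$. We also fix a compact set $\widehat{M}\subseteq\R^{N}$, a closed ball $K\supseteq N_{2}\widehat{M}$ and a number $\rho_{*}>0$ with
\begin{equation*}
R:=(2m+\sqrt{N})\rho_{*}<1.
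\end{equation*}
The set $\Omega$ is either $\R^{N}$ or the half-space $\{y_{N}>0\}$. The second case is only needed for manifolds with boundary. We denote by $C$ constants which depend only on $m$ and $k$.

\subsection{Definition of the cuts $\Pi_{c}$}\label{Sec cuts}

\begin{lemma}\label{Lemma cuts}
There are $\theta,\beta\in(0,1)$, depending only on $N,k,m,\eta$, with the following property. Let $\rho>0$. Suppose given at most $D$ finite measures on $\R^{N}$, and at most $D$ finite lists $(Z_{i})_{i}$ of cycles in $\cZ_{k}(\R^{N})$, each list satisfying
\begin{equation}\label{Eq small list}
\sum_{i}\Fill(Z_{i})<\theta\rho^{k+1}.
\end{equation}
Let $\Gamma$ be the group generated by all these cycles. Then there are a grid of width $\rho$ and, for each of its cubes $c$, a homomorphism $\Pi_{c}:\Gamma\to\cZ_{k}(\R^{N})$ such that
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $\spt\Pi_{c}Z\subseteq\overline{c}\cap N_{\rho}\spt Z$ and $\sum_{c}\Pi_{c}Z=Z$ for every $Z\in\Gamma$.
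\item\label{A2} $\sum_{i,c}\mass(\Pi_{c}Z_{i}-Z_{i}\llcorner c)\leq\eta\sum_{i}\mass(Z_{i})$ for each list.
\item\label{A3} $\sum_{i,c}\Fill(\Pi_{c}Z_{i})\leq3\sum_{i}\Fill(Z_{i})$ for each list.
\item\label{A4} Each given measure $\mu$ satisfies $\mu(\Sigma)\leq\eta\mu(\R^{N})$, where $\Sigma=N_{\beta\rho}\bigcup_{c}\partial c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\begin{equation*}
r=\frac{\eta\rho}{32D^{2}Nc_{N}},\qquad\theta=\frac{(r/\rho)^{k+1}}{6Dc_{N}},\qquad\beta=\frac{\eta}{8DN}.
\end{equation*}
Choose $Q_{i}$ with $\partial Q_{i}=Z_{i}$ and $\mass(Q_{i})\leq\frac{3}{2}\Fill(Z_{i})$, and apply Theorem \ref{Thm deformation} to the complex generated by all the $Q_{i}$. We use twice the following consequence of Markov's inequality: given at most $3D$ nonnegative integrable functions on a probability space, there is a set of positive measure on which each is at most $4D$ times its mean.

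First, we can choose $a$ so that $P=P_{a}$ and $H=H_{a}$ satisfy, for each list,
\begin{gather*}
\sum_{i}\mass(PQ_{i})\leq4Dc_{N}\sum_{i}\mass(Q_{i})<r^{k+1},\\
\sum_{i}\mass(HQ_{i})\leq4Dc_{N}r\sum_{i}\mass(Q_{i}),\qquad\sum_{i}\mass(HZ_{i})\leq4Dc_{N}r\sum_{i}\mass(Z_{i}).
\end{gather*}
A nonzero cellular $(k+1)$-chain has mass at least $r^{k+1}$. Thus $PQ_{i}=0$, and $P$ vanishes on $\Gamma$. It follows that $Z=\partial HZ$ for $Z\in\Gamma$, and that $HZ_{i}=Q_{i}-\partial HQ_{i}$.

Second, the mean of $\mu(\Sigma)$ over all grids of width $\rho$ is at most $2N\beta\mu(\R^{N})$. By this and \eqref{Eq slicing}, there is a grid for which \ref{A4} holds and, for each list,
\begin{equation}\label{Eq slices small}
\sum_{i,c}\mass(S_{c}(HQ_{i}))\leq\eta\sum_{i}\mass(Q_{i}),\qquad\sum_{i,c}\mass(S_{c}(HZ_{i}))\leq\eta\sum_{i}\mass(Z_{i}).
\end{equation}
Define $\Pi_{c}Z=\partial((HZ)\llcorner c)$. This is additive in $Z$, and \ref{A1} holds because $c_{N}r\leq\rho$. Moreover
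\begin{equation*}
\Pi_{c}Z_{i}=Z_{i}\llcorner c+S_{c}(HZ_{i})\qquad\text{and}\qquad\Pi_{c}Z_{i}=\partial\big(Q_{i}\llcorner c+S_{c}(HQ_{i})\big).
\end{equation*}
Together with \eqref{Eq slices small}, the first identity gives \ref{A2} and the second gives \ref{A3}.
\end{proof}

\begin{definition}\label{Def admissible}
Let $T\in\cZ_{k}(\R^{N})$ be supported in $\widehat{M}$. A triple $(T,\rho,\delta)$ is \emph{admissible} if
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} $0<\rho\leq\rho_{*}$, and $\|T\|(c)\leq\eta$ for every cube $c$ of side $\rho$.
\item\label{B2} $0<\delta\leq\frac{1}{2}3^{-m}\theta\rho^{k+1}$.
\item\label{B3} Every $Z\in\mathcal{B}(T,\delta)$ satisfies $\mass(T)\leq\mass(Z)+\eta$ and, for all Borel sets $E$,
\begin{equation*}
\|T\|(E\cap\Omega)\leq\|Z\|((N_{\beta\rho}E)\cap\Omega)+\eta.
\end{equation*}
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lemma admissible}
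For every such $T$ and all sufficiently small $\rho>0$, there is $\delta$ such that $(T,\rho,\delta)$ is admissible.
\end{lemma}

\begin{proof}
Condition \ref{B1} holds for small $\rho$ because $\|T\|$ has no atoms. Intersecting $\Omega$ with the open cubes of a generic fine grid, we find disjoint open sets $O_{1},\dots,O_{q}\subseteq\Omega$ of diameter less than $\beta\rho$ which cover $\|T\|$-almost all of $\Omega$. By lower semicontinuity, if $\delta$ is small then every $Z\in\mathcal{B}(T,\delta)$ has $\mass(T)\leq\mass(Z)+\eta$ and $\|T\|(O_{i})\leq\|Z\|(O_{i})+\eta/q$ for all $i$. Adding over the $O_{i}$ which meet $E$ gives \ref{B3}.
\end{proof}

\subsection{Definition of the contractions $h_{c,\lambda}$}

\begin{lemma}\label{Lemma clock}
For every $\kappa>0$ there are $\kappa$-Lipschitz functions $u_{\lambda}:K\to[0,1]$, $\lambda\in[0,1]$, with $u_{0}=0$, $u_{1}=1$ and the following property. For each $j\geq1$ there is $\gamma_{j}>0$ such that, if $|\lambda-\lambda'|<\gamma_{j}$, then $\{u_{\lambda}\neq u_{\lambda'}\}$ is covered by two sets of diameter at most $2^{-j}$.
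\end{lemma}

\begin{proof}
We construct finite sets $\{0,1\}=J_{0}\subseteq J_{1}\subseteq\dots\subseteq[0,1]$ and functions $u_{\lambda}$ for $\lambda\in J_{j}$ which are nondecreasing in $\lambda$ and $(1-2^{-j})\kappa$-Lipschitz. For $j\geq1$, consecutive functions will differ only on a set of diameter at most $2^{-j}$.

Suppose this has been done for $J_{j}$, and let $u\leq u+f$ be two consecutive functions. Take a Lipschitz partition of unity $\chi_{1},\dots,\chi_{q}$ on $K$ with supports of diameter at most $2^{-j-1}$. For a large integer $I$, consider in lexicographic order the functions
\begin{equation*}
u+\frac{i}{I}f+\frac{1}{I}(\chi_{1}+\dots+\chi_{l})f,\qquad0\leq i<I,\quad1\leq l\leq q.
\end{equation*}
They increase from $u$ to $u+f$, and each step is of the form $\chi_{l}f/I$. The function $u+\frac{i}{I}f$ is a convex combination of $u$ and $u+f$, so it is $(1-2^{-j})\kappa$-Lipschitz. The last summand is $2^{-j-1}\kappa$-Lipschitz if $I$ is large. We assign these functions to equally spaced parameters between those of $u$ and $u+f$. Doing so for every consecutive pair defines $J_{j+1}$.

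For arbitrary $\lambda$, let $u_{\lambda}$ be the supremum of the $u_{\lambda'}$ with $\lambda'\in\bigcup_{j}J_{j}$ and $\lambda'\leq\lambda$. These functions are $\kappa$-Lipschitz and nondecreasing in $\lambda$. Let $\gamma_{j}$ be the least gap of $J_{j}$. If $|\lambda-\lambda'|<\gamma_{j}$, both parameters lie in the union of at most two adjacent intervals of $J_{j}$, and the claim follows by monotonicity.
\end{proof}

We fix such functions for $\kappa=\eta/\diam K$. For each cube $c\subseteq K$ we choose a point $y_{c}\in c$, taking $y_{c}\notin\Omega$ whenever $c\not\subseteq\Omega$.

\begin{definition}
Let $h_{c,\lambda}:K\to K$ be given by $h_{c,\lambda}(y)=y_{c}+u_{\lambda}(y)(y-y_{c})$.
\end{definition}

These maps are $(1+\eta)$-Lipschitz, $h_{c,0}$ is constant and $h_{c,1}$ is the identity.

\begin{lemma}\label{Lemma continuity}
The map $(\lambda,A)\mapsto(h_{c,\lambda})_{\#}A$ is jointly continuous when rectifiable $k$-chains in $K$ are given the mass topology.
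\end{lemma}

\begin{proof}
We have
\begin{equation*}
\mass\big((h_{c,\lambda'})_{\#}A'-(h_{c,\lambda})_{\#}A\big)\leq(1+\eta)^{k}\big(\mass(A'-A)+2\|A\|(\{u_{\lambda}\neq u_{\lambda'}\})\big).
\end{equation*}
The last term tends to $0$ as $\lambda'\to\lambda$, by Lemma \ref{Lemma clock} and because $\|A\|$ has no atoms.
\end{proof}

\subsection{Interpolation formula}\label{Sec formula}

Let $\mathcal{N}$ be a simplicial complex, possibly infinite, in which the closed star of each vertex has at most $m$ vertices. Then each vertex lies in at most $D$ simplices. Suppose that the vertices are totally ordered, that each vertex $v$ carries an admissible triple $(T_{v},\rho_{v},\delta_{v})$, and that
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} If $v<w$, then $\rho_{v}\geq\rho_{w}$.
\item\label{C2} If $v$ and $w$ are adjacent, then $\Fill(T_{v}-T_{w})<\delta_{v}+\delta_{w}$.
\item\label{C3} There is no infinite edge path $v_{0}<v_{1}<v_{2}<\cdots$.
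\end{enumerate}
The vertices of a simplex are always listed in increasing order.

We are going to choose, for each vertex $v$, a grid of width $\rho_{v}$ and operators $\Pi^{v}_{c}$ so that the cycles
\begin{equation}\label{Eq pieces}
Z_{v_{0}\dots v_{j}}(c_{0},\dots,c_{j-1})=\Pi^{v_{0}}_{c_{0}}\cdots\Pi^{v_{j-1}}_{c_{j-1}}(T_{v_{j}}-T_{v_{j-1}})
\end{equation}
are defined for every simplex $v_{0}\dots v_{j}$ with $j\geq1$. By \ref{C3} we can proceed by well-founded recursion, so assume that the choice has been made at all neighbors of $v$ which are larger than $v$. To each simplex $v_{0}\dots v_{j}$ with $v_{0}=v$ and $j\geq1$ we associate a list. For $j=1$ it consists of the single cycle $T_{v_{1}}-T_{v_{0}}$. For $j\geq2$ it consists of the finitely many nonzero cycles $Z_{v_{1}\dots v_{j}}(c_{1},\dots,c_{j-1})$. By \ref{A3}, \ref{C2}, \ref{B2} and \ref{C1}, the sum of $\Fill$ over this list is at most
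\begin{equation*}
3^{j-1}\Fill(T_{v_{j}}-T_{v_{j-1}})<\theta\rho_{v}^{k+1}.
\end{equation*}
We apply Lemma \ref{Lemma cuts} with $\rho=\rho_{v}$ to these lists and to the measures $\|T_{w}\|$, for $w$ equal or adjacent to $v$. This gives the grid, the operators $\Pi^{v}_{c}$ and a set $\Sigma_{v}$ as in \ref{A4}.

\begin{remark}\label{Rk support}
By \ref{A1}, a point $y$ in the support of \eqref{Eq pieces} lies within distance $m\rho_{*}$ of $\widehat{M}$ and of each cube $c_{i}$. Hence these cubes are contained in $K$, and all the $y_{c_{i}}$ lie in the closed ball of radius $(m+\sqrt{N})\rho_{*}$ about $y$. That ball is preserved by the maps $h_{c_{i},\lambda}$. So any composition of these maps sends $y$ into $N_{R}\widehat{M}$.
\end{remark}

Let $\cC_{v}=\{c^{1},\dots,c^{q}\}$ be the cubes of the grid of $v$ which are contained in $K$. For $s\in[0,1]$ and $c=c^{a}$ set
\begin{equation*}
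\lambda^{v}_{c}(s)=\min\{1,\max\{0,qs-a+1\}\},\qquad h^{v}_{c}(s)=h_{c,\lambda^{v}_{c}(s)}.
\end{equation*}
All these coefficients are $0$ for $s=0$ and $1$ for $s=1$. For each $s$, at most one of them lies in $(0,1)$.

\begin{definition}
For a simplex $\sigma=v_{0}\dots v_{l}$ and $s=(s_{0},\dots,s_{l-1})\in[0,1]^{l}$ let
\begin{equation}\label{Eq formula}
\Psi_{\sigma}(s)=T_{v_{0}}+\sum_{j=1}^{l}\sum_{\underline{c}}\big(h^{v_{0}}_{c_{0}}(s_{0})\circ\dots\circ h^{v_{j-1}}_{c_{j-1}}(s_{j-1})\big)_{\#}Z_{v_{0}\dots v_{j}}(\underline{c}),
\end{equation}
where $\underline{c}=(c_{0},\dots,c_{j-1})$ ranges over $\cC_{v_{0}}\times\dots\times\cC_{v_{j-1}}$.
\end{definition}

This is a cycle supported in $N_{R}\widehat{M}$. By Lemma \ref{Lemma continuity} it is a mass continuous function of $s$.

\begin{lemma}\label{Lemma faces}
The maps $\Psi_{\sigma}$ induce a mass continuous map $\Psi:|\mathcal{N}|\to\cZ_{k}(\R^{N})$.
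\end{lemma}

\begin{proof}
If $s_{i}=0$, every composition in \eqref{Eq formula} with $j>i$ is constant. Therefore
\begin{equation}\label{Eq face 0}
\Psi_{\sigma}(s)=\Psi_{v_{0}\dots v_{i}}(s_{0},\dots,s_{i-1}).
\end{equation}
If $s_{i}=1$, we claim that
\begin{equation}\label{Eq face 1}
\Psi_{\sigma}(s)=\Psi_{\sigma\setminus v_{i}}(s_{0},\dots,s_{i-1},s_{i+1},\dots,s_{l-1}).
\end{equation}
Indeed, all the maps $h^{v_{i}}_{c_{i}}(1)$ are the identity, so in the terms with $j>i$ we can add over $c_{i}$ first. By additivity and \ref{A1}, this deletes $\Pi^{v_{i}}_{c_{i}}$ from \eqref{Eq pieces}. The terms with $j<i$ and with $j>i+1$ are then terms of the right hand side of \eqref{Eq face 1}. If $i\geq1$, the terms with $j=i$ and $j=i+1$ are obtained by applying the same additive operations to $T_{v_{i}}-T_{v_{i-1}}$ and to $T_{v_{i+1}}-T_{v_{i}}$. They add up to the remaining term, which corresponds to $T_{v_{i+1}}-T_{v_{i-1}}$. If $i=0$, the term with $j=1$ changes $T_{v_{0}}$ into $T_{v_{1}}$. This proves the claim.

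We map the cube $[0,1]^{l}$ onto $\sigma$ by the barycentric coordinates
\begin{equation*}
t_{i}=s_{0}\cdots s_{i-1}(1-s_{i})\quad(i<l),\qquad t_{l}=s_{0}\cdots s_{l-1}.
\end{equation*}
A point of $\sigma$ determines the $s_{i}$ up to and including the first one which vanishes. By \eqref{Eq face 0}, $\Psi_{\sigma}$ descends to a continuous map on $\sigma$. The face $t_{i}=0$ is parametrized in the same way by $\{s_{i}=1\}$ if $i<l$, and by $\{s_{l-1}=0\}$ if $i=l$. By \eqref{Eq face 0} and \eqref{Eq face 1} the maps agree on common faces, and $\mathcal{N}$ is locally finite.
\end{proof}

\subsection{Mass estimate}\label{Sec estimates}

\begin{proposition}\label{Prop estimate}
Let $\xi$ be a point of a simplex $\sigma$ of $\mathcal{N}$, and let $Z\in\bigcap_{v\in\sigma}\mathcal{B}(T_{v},\delta_{v})$. Then
\begin{align}
\Fill(\Psi(\xi)-Z)&\leq C\max_{v\in\sigma}\delta_{v},\label{Eq est fill}\\
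\mass(\Psi(\xi)-Z)&\leq C\max_{v\in\sigma}\mass(T_{v}-Z),\label{Eq est close}\\
\|\Psi(\xi)\|(\Omega)&\leq\|Z\|(\Omega)+C\eta(1+\mass(Z)).\label{Eq est mass}
\end{align}
\end{proposition}

\begin{proof}
Write $\sigma=v_{0}\dots v_{l}$ and $\Psi(\xi)=\Psi_{\sigma}(s)$. We use the index $j$ in place of $v_{j}$, and we denote $\Delta_{j}=T_{j}-T_{j-1}$.

By \ref{A3}, $\sum_{\underline{c}}\Fill(Z_{0\dots j}(\underline{c}))\leq3^{j}\Fill(\Delta_{j})$. Fillings can be taken inside the convex set $K$, where the compositions in \eqref{Eq formula} are $(1+\eta)^{m}$-Lipschitz. This gives \eqref{Eq est fill}.

Next we claim that
\begin{equation}\label{Eq iterated}
\sum_{\underline{c}}\mass\big(Z_{0\dots j}(\underline{c})-\Delta_{j}\llcorner(c_{0}\cap\dots\cap c_{j-1})\big)\leq((1+\eta)^{j}-1)\mass(\Delta_{j}).
\end{equation}
To see it, apply the operators in \eqref{Eq pieces} one at a time. Suppose that at some stage the pieces differ from the corresponding restrictions of $\Delta_{j}$ by a total mass of at most $e\mass(\Delta_{j})$. Then their total mass is at most $(1+e)\mass(\Delta_{j})$, and by \ref{A2} the next operator replaces $e$ by $e+\eta(1+e)$. Starting from $e=0$ we get \eqref{Eq iterated}. In particular $\sum_{\underline{c}}\mass(Z_{0\dots j}(\underline{c}))\leq(1+\eta)^{j}\mass(\Delta_{j})$, which gives \eqref{Eq est close}.

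It remains to prove \eqref{Eq est mass}. By \ref{B3}, $\mass(T_{j})\leq\mass(Z)+1$ for every $j$. For a rectifiable $k$-chain $A$ in $\widehat{M}$, set $\Phi_{0}A=A$ and
\begin{equation*}
\Phi_{j}A=\sum_{\underline{c}}\big(h^{0}_{c_{0}}(s_{0})\circ\dots\circ h^{j-1}_{c_{j-1}}(s_{j-1})\big)_{\#}\big(A\llcorner(c_{0}\cap\dots\cap c_{j-1})\big).
\end{equation*}
If $y\in c_{0}\cap\dots\cap c_{j-1}$ lies outside $\Omega$, then so do all the points $y_{c_{i}}$. The complement of $\Omega$ is convex, so the image of $y$ also lies outside $\Omega$. Hence
\begin{equation}\label{Eq Phi}
\|\Phi_{j}A\|(\Omega)\leq(1+\eta)^{km}\|A\|(\Omega).
\end{equation}
By \eqref{Eq iterated}, $\Psi(\xi)$ differs by a chain of mass at most $C\eta(1+\mass(Z))$ from
\begin{equation}\label{Eq telescoping}
\Psi'=T_{0}+\sum_{j=1}^{l}\Phi_{j}\Delta_{j}=\sum_{j=0}^{l-1}(\Phi_{j}-\Phi_{j+1})T_{j}+\Phi_{l}T_{l}.
\end{equation}

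For $j<l$ let $A_{j}$ be the union of the cubes $c\in\cC_{j}$ with $\lambda^{j}_{c}(s_{j})=0$, and let $A_{l}=\R^{N}$. The sets
\begin{equation*}
E_{j}=A_{j}\setminus\bigcup_{i<j}A_{i},\qquad0\leq j\leq l,
\end{equation*}
are disjoint. For $j<l$, we evaluate $\Phi_{j}-\Phi_{j+1}$ on the different parts of $T_{j}$.
\begin{itemize}
\item On $\bigcup_{i<j}A_{i}$, both operators vanish.
\item On the cubes with $\lambda^{j}_{c}(s_{j})=1$, the two operators agree.
\item On $E_{j}$, the operator $\Phi_{j+1}$ vanishes.
\item The rest of $T_{j}$ lies in the only possible cube of $\cC_{j}$ with $\lambda^{j}_{c}(s_{j})\in(0,1)$. By \ref{B1} its mass is at most $\eta$.
\end{itemize}
Similarly, $\Phi_{l}T_{l}=\Phi_{l}(T_{l}\llcorner E_{l})$. From \eqref{Eq Phi} and \eqref{Eq telescoping} we obtain
\begin{equation}\label{Eq main term}
\|\Psi'\|(\Omega)\leq(1+\eta)^{km}\sum_{j=0}^{l}\big(\|T_{j}\|(E_{j}\cap\Omega)+2\eta\big).
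\end{equation}

Let $E_{j}'=E_{j}\setminus\bigcup_{i\leq j}\Sigma_{i}$. Whether a point belongs to $E_{j}$ depends only on the cubes of the grids of $v_{0},\dots,v_{j}$ which contain it. For $i\leq j$, the points of $E_{j}'$ are at distance greater than $\beta\rho_{i}\geq\beta\rho_{j}$ from the walls of the $i$-th grid. Therefore $N_{\beta\rho_{j}}E_{j}'\subseteq E_{j}$. By \ref{A4} and \ref{B3},
\begin{equation*}
\|T_{j}\|(E_{j}\cap\Omega)\leq\|T_{j}\|(E_{j}'\cap\Omega)+m\eta\mass(T_{j})\leq\|Z\|(E_{j}\cap\Omega)+\eta+m\eta\mass(T_{j}).
\end{equation*}
Since the $E_{j}$ are disjoint, substituting this into \eqref{Eq main term} gives \eqref{Eq est mass}.
\end{proof}

\subsection{Passing to Riemannian manifolds}\label{Sec manifolds}

If $\partial M=\emptyset$, we let $\widehat{M}=M$, embed it isometrically in $\R^{N}$ by Nash's theorem \cite{Nash}, and take $\Omega=\R^{N}$. If $\partial M\neq\emptyset$, we let $\widehat{M}$ be the double of $M$, take $\Omega=\{y_{N}>0\}$ and use the following embedding.

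\begin{lemma}\label{Lemma embedding}
For every $\gamma>0$, after a $(1+\gamma)$-bilipschitz change of the metric of $M$, the double $\widehat{M}$ is smooth and has an isometric embedding in some $\R^{N}$ with the following properties. The set $\widehat{M}\cap\Omega$ is $M\setminus\partial M$, and $\widehat{M}\cap\{|y_{N}|<a\}=\partial M\times(-a,a)$ for some $a>0$.
\end{lemma}

\begin{proof}
A $C^{0}$-small change makes the metric a product on a thin collar $\partial M\times[0,w]$. Let $\iota$ be an isometric embedding of the resulting double in $\R^{N-1}$. For $0<a<b\ll w$, choose smooth odd nondecreasing functions $f,g$ with $(f')^{2}+(g')^{2}=1$, such that $g(t)=t$ on $[0,a]$ and $g$ is constant on $[b,\infty)$. Then $f(t)=t-b'$ for $t\geq b$, where $0<b'\leq b$. On the collar consider the map
\begin{equation*}
(p,t)\mapsto(\iota(p,f(t)),g(t)),\qquad|t|\leq w+b',
\end{equation*}
and extend it by $(\iota,\pm g(b))$ on the two halves. This is an isometric embedding of the double of $M$ with its collar lengthened by $b'$, and it has the required properties. The lengthening is a bilipschitz change with constant tending to $1$ as $b/w\to0$.
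\end{proof}

For $T\in\cZ_{k}$ let $\widehat{T}=T-\mathbf{r}_{\#}T$, where $\mathbf{r}$ is the reflection of the double. In the closed case let $\widehat{T}=T$. As $\mathbf{r}_{\#}$ fixes the flat chains supported in $\partial M$, $\widehat{T}$ is a cycle and $T\mapsto\widehat{T}$ is Lipschitz for both $\cF$ and $\mass$. We have
\begin{equation}\label{Eq double}
\|\widehat{T}\|(\Omega)=\mass(T),\qquad\mass(\widehat{T})\leq2\mass(T).
\end{equation}

For small $R$, the nearest point projection $\pi:N_{2R}\widehat{M}\to\widehat{M}$ has differential of norm at most $1+\gamma$. It sends points outside $\Omega$ to points outside $\Omega$, because it preserves $y_{N}$ near $\{y_{N}=0\}$. For a cycle $Z$ supported in $N_{R}\widehat{M}$ define
\begin{equation*}
\Theta(Z)=(\pi_{\#}Z)\llcorner\Omega\in\cZ_{k}.
\end{equation*}
Then
\begin{equation}\label{Eq Theta}
\Theta(\widehat{T})=T,\qquad\mass(\Theta(Z))\leq(1+\gamma)^{k}\|Z\|(\Omega).
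\end{equation}
The homomorphism $\Theta$ is thus Lipschitz for the mass. It is also uniformly continuous from $\Fill$ to $\cF$. Indeed, $\pi$ extends to a Lipschitz map of $\R^{N}$, and restricting an identity $\pi_{\#}Z=A+\partial B$ to $\Omega$ produces an error supported in $\partial M$.

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{Thm main} and \ref{Thm nbhd}]
We prove both at once by allowing $L=\infty$, in which case $\cO$ will be all of $\cZ_{k}$.

\textbf{Choice of the constants.} For $p\in\mathbb{N}$ and $z\in\Z^{d}$ consider the open sets
\begin{equation*}
B_{p,z}=B(2^{-p}z,2^{-p}\sqrt{d})\subseteq\R^{d},\qquad U_{p,z}=B_{p,z}\times(p-1,p+1).
\end{equation*}
For each $p$ the balls $B_{p,z}$ cover $\R^{d}$. There is $m=m(d)$ such that each $U_{p,z}$ meets at most $m$ of these sets, itself included. We use this value of $m$. We take $\gamma$ and $\eta$ small in terms of $\varepsilon$, $m$, $k$ and, if it is finite, $L$. We then fix the embedding of Section \ref{Sec manifolds} and take $\rho_{*}$ small. The change of metric multiplies masses by at most $(1+\gamma)^{k}$, which is absorbed in the choice of $\gamma$.

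For each $T\in\cZ_{k}$ with $\mass(T)\leq L$, choose an admissible triple $(\widehat{T},\rho_{T},\delta_{T})$ by Lemma \ref{Lemma admissible}. Let $\cO$ be the set of $S\in\cZ_{k}$ such that $\widehat{S}\in\mathcal{B}(\widehat{T},\delta_{T}/2)$ for some such $T$. It is open, it contains $\{\mass\leq L\}$, and it does not depend on $X$ or $F$. Now let $F:X\to\cO$ be as in the statement, and write $\widehat{F}(x)=\widehat{F(x)}$.

\textbf{Reference cycles.} We construct finite open covers $\cR_{0},\cR_{1},\dots$ of $X$. Each member $O$ will carry an admissible triple $(T,\rho,\delta)$ with
\begin{equation}\label{Eq reference}
\widehat{F}(O)\subseteq\mathcal{B}(T,\delta/2).
\end{equation}
For $\cR_{0}$ we use finitely many of the triples which define $\cO$, with $O=\widehat{F}^{-1}(\mathcal{B}(T,\delta/2))$.

Let $j\geq1$. For each $y\in X$ choose an admissible triple $(\widehat{F}(y),\rho,\delta)$, with $\rho$ smaller than $1/j$ and than all the scales used in $\cR_{j-1}$. Choose an open neighborhood $O\subseteq B(y,1/j)$ of $y$ in $X$ which satisfies \eqref{Eq reference}, and which is disjoint from $Y$ if $y\notin Y$. Let $\cR_{j}$ be a finite subcover.

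We use the covers in the order
\begin{equation*}
(j_{1},j_{2},j_{3},\dots)=(0,2,1,4,3,6,5,\dots).
\end{equation*}
The purpose of this order is to obtain \ref{C3}. Choose integers $p_{1}<p_{2}<\cdots$ such that $2^{1-p_{i}}\sqrt{d}$ is smaller than a Lebesgue number of $\cR_{j_{i}}$.

Let $\mathcal{N}$ be the nerve of the cover of $X\times[p_{1},\infty)$ by its nonempty intersections with the sets $U_{p,z}$, $p\geq p_{1}$. The vertices $(p,z)$ with $p_{i}\leq p<p_{i+1}$ form a finite set, which we call the $i$-th block. For each such vertex, $B_{p,z}\cap X$ is contained in a member of $\cR_{j_{i}}$, and we give the vertex the triple of that member. We order the vertices by decreasing scale, breaking ties arbitrarily.

Condition \ref{C1} holds by construction, and \ref{C2} follows from \eqref{Eq reference}. An edge joins vertices in the same block or in consecutive blocks. For $i$ even, $j_{i}$ is larger than $j_{i-1}$ and $j_{i+1}$, so the scales in the $i$-th block are strictly smaller than those in both neighboring blocks. An increasing edge path therefore cannot leave an even block. So it stays in finitely many blocks, which proves \ref{C3}.

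\textbf{The homotopy.} Let $\xi:X\times[p_{1},\infty)\to|\mathcal{N}|$ be the map given by a partition of unity subordinate to the cover, and let $\Psi$ be given by Lemma \ref{Lemma faces}. Define $F_{0}=F$ and
\begin{equation*}
F_{t}(x)=\Theta\big(\Psi(\xi(x,p_{1}/t))\big),\qquad0<t\leq1.
\end{equation*}
This is mass continuous on $X\times(0,1]$. Let $\sigma$ be the smallest simplex containing $\xi(x,p_{1}/t)$. By \eqref{Eq reference}, Proposition \ref{Prop estimate} applies to $\sigma$ with $Z=\widehat{F}(x)$.

We have $\delta_{v}\leq\rho_{v}\leq\rho_{*}$, and the scales of the vertices of $\sigma$ tend to $0$ as $t\to0$, uniformly in $x$. Hence \eqref{Eq est fill} gives conclusion (2) if $\rho_{*}$ is small, and it also gives flat continuity at $t=0$. By \eqref{Eq est mass}, \eqref{Eq double} and \eqref{Eq Theta},
\begin{equation}\label{Eq final}
\mass(F_{t}(x))\leq(1+\gamma)^{k}\big(\mass(F(x))+C\eta(1+2\mass(F(x)))\big),
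\end{equation}
which gives conclusion (3).

Suppose that $x\in Y$ and that $t$ is small. Each vertex of $\sigma$ received its triple from a set $O\in\cR_{j}$ which contains $x$, with $j$ large. So its cycle is $\widehat{F}(y)$ for some $y\in Y$ with $|y-x|<1/j$. Since $F|_{Y}$ is uniformly continuous in mass, \eqref{Eq est close} shows that $\mass(F_{t}(x)-F(x))\to0$ as $t\to0$, uniformly on $Y$. This completes the proof of (1).

Finally, let $L<\infty$ and $t=1$. Then all the vertices of $\sigma$ lie in the first block. Let $v$ be one for which $\delta_{v}$ is least. For every vertex $w$ of $\sigma$, \eqref{Eq reference} gives
\begin{equation*}
\Fill(T_{v}-T_{w})<\frac{\delta_{v}}{2}+\frac{\delta_{w}}{2}\leq\delta_{w}.
\end{equation*}
So we can also apply Proposition \ref{Prop estimate} with $Z=T_{v}$, which equals $\widehat{T}$ for some $T$ with $\mass(T)\leq L$. We obtain \eqref{Eq final} with $T$ in place of $F(x)$ on the right hand side, and therefore $\mass(F_{1}(x))\leq L+\varepsilon$.
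\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor widths}]
The image of a mass continuous map on a compact space is covered by finitely many small balls for the mass. As a single cycle has no concentration of mass, such a map satisfies \eqref{Eq ncm}. Together with the definitions, this gives
\begin{equation*}
W^{+}(\alpha)\leq W_{\cF}(\alpha)\leq W_{\mathrm{nc}}(\alpha)\leq W_{\mass}(\alpha).
\end{equation*}
Let $L>W^{+}(\alpha)$ and $\varepsilon>0$, let $q$ be the degree of $\alpha$, and take $\cO$ from Theorem \ref{Thm nbhd} with $d=2q+1$. Then $\alpha|_{\cO}\neq0$, so $\alpha$ is nonzero on some singular $q$-cycle of $\cO$. Hence there are a finite $q$-dimensional complex $X$ and a flat continuous map $F:X\to\cO$ with $F^{*}\alpha\neq0$. Since $X$ embeds in $\R^{d}$, the map $F$ is homotopic to a mass continuous family with masses at most $L+\varepsilon$. Thus $W_{\mass}(\alpha)\leq L+\varepsilon$.
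\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor homotopy}]
If the supremum of the mass along a family is less than $L$, the same is true along the homotopy of Theorem \ref{Thm main} for small $\varepsilon$. Taking $Y=\emptyset$ proves surjectivity.

For injectivity, let $F:X\times[0,1]\to\cZ_{k}$ be a flat continuous homotopy between two mass continuous maps, along which the supremum of the mass is less than $L$. Apply Theorem \ref{Thm main} to $F$ with $Y=X\times\{0,1\}$. The deformations of the two ends, concatenated with $F_{1}$, form a mass continuous homotopy with the same property.

The same two arguments without a mass bound show that $(\cZ_{k},\mass)\to(\cZ_{k},\cF)$ induces a bijection on free homotopy classes of maps from any finite complex. Both spaces are topological abelian groups, so free homotopies can be turned into based ones by translation. Therefore the map is a weak homotopy equivalence.
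\end{proof}

\end{document}
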